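\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[equation]{Example}

\newcommand{\g}{\mathfrak g}
\newcommand{\U}{\mathbf U}
\newcommand{\Um}{\widetilde{\mathbf U}}
\newcommand{\B}{\mathbf B}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\A}{\mathbf A_0}
\newcommand{\te}{\tilde e}
\newcommand{\tf}{\tilde f}
\newcommand{\ul}{\underline}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\title{Two--sided cells of quantum Kac--Moody algebras}
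\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\g$ be a symmetrizable Kac--Moody Lie algebra, $\Um=\bigoplus_\lambda \U a_\lambda$ its modified quantum enveloping algebra, and $\B$ the global crystal basis of $\Um$. The ideals spanned by subsets of $\B$ divide $\B$ into cells. In finite type the decomposition into two--sided cells is a refined Peter--Weyl theorem, and Lusztig \cite{Lu-v} isolated three properties which allow one to pass from $\Um$ to a limit ring at $q=0$. His conjectures for affine $\g$ were proved by McGerty \cite{Mc} in type $A$ and by Beck--Nakajima \cite{BN} in general. Both proofs rest on an explicit description of the cells, by affine Hecke algebras in one case and by level zero extremal weight modules in the other. No such description exists in indefinite type. As far as we know, even the finiteness of the $a$--function was open there.

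This paper has two parts. In the first we establish the cell theory of $\Um$ for every symmetrizable $\g$ (Theorems~\ref{thm:cells}, \ref{thm:J} and Corollary~\ref{cor:PW}).
\begin{enumerate}
\item Each two--sided cell has a finite invariant $m$, its \emph{mass}, which is strictly monotone for the order on cells. On the part of the cell in $\U a_\nu$, Lusztig's $a$--function equals $m-(\nu,\nu)/2$.
\item Each left cell contains exactly one distinguished involution, which is detected by the inner product. The cell is an almost orthonormal basis of an integrable module whose weights $\mu$ satisfy $(\mu,\mu)\le 2m$.
\item The limit ring $J$ exists and has a generalized unit. The left and right actions of $\Um$ on a cell commute even if they are given independent parameters $q$, $q'$.
\end{enumerate}

In the second part we study the cell of an idempotent $a_\lambda$. Its mass is $(\lambda,\lambda)/2$. Its left cell module is a quotient $V^{\min}(\lambda)$ of Kashiwara's extremal weight module $V(\lambda)$, and the endomorphism ring of $V^{\min}(\lambda)$ has structure constants independent of $q$ (Theorem~\ref{thm:Vmin}). The almost orthonormality of the global basis of $V(\lambda)$, known in affine type \cite{Nak,BN}, fails in indefinite type, but it always holds for $V^{\min}(\lambda)$. For a global basis element $b$ of $\U^-$ and all $\lambda$ outside finitely many hyperplanes, we find an idempotent in the cell of $ba_\lambda$ (Theorem~\ref{thm:polytope}). This leads to a linkage principle in which imaginary roots take part. If $\beta$ is an indivisible positive root and $\lambda$ is a generic solution of $2(\lambda,\beta)=(\beta,\beta)$, then $a_\lambda$ and $a_{\lambda-\beta}$ lie in one cell, and exactly $\dim\g_\beta$ elements of that cell lie in $a_{\lambda-\beta}\U^-a_\lambda$ (Theorem~\ref{thm:link}).

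Our model is Lusztig's theory for Hecke algebras \cite[Ch.~15, 16]{Lu-H}, and the use of the inner product follows \cite{Mc}. That theory needs positivity, which Fang--He recently proved for $\Um$ in symmetric type \cite{FH1,FH2,FH3}. It also needs a bounded $a$--function, and generators acting through a $W$--graph. Both fail for $\Um$, and three arguments replace them. Boundedness is replaced by an adjunction in the categorified quantum group, in the spirit of \cite{MM}. Monotonicity of the mass comes from the relative hard Lefschetz theorem; compare \cite{EW}. Finally, we obtain a $W$--graph by attaching long tails of type $A$ to the Dynkin diagram.

Our description of the cells is less explicit than that of \cite{BN}. We expect every two--sided cell to contain some $a_\lambda$, as in finite and affine type, but we do not prove this. For non-symmetric $\g$ the unit of $J$ involves signs which we do not determine.

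In \S2 we collect the results that we use. In \S3 we reduce computations in $\Um$ to the negative part of a larger algebra. The mass is studied in \S4, the limit ring in \S5, and the cells of idempotents in \S6.

\section{Preliminaries}

\subsection{Quantum Kac--Moody algebras}

Let $I$ be the finite set of vertices, $P$ the weight lattice, $P_+$ the set of dominant weights, and $Q_+$ the positive cone in the root lattice $Q$. We assume that the simple roots are linearly independent and that $P$ contains fundamental weights $\Lambda_i$. The invariant form satisfies $(\alpha_i,\alpha_i)\in2\Z_{>0}$, and $\g$ is \emph{symmetric} if $(\alpha_i,\alpha_i)=2$ for all $i$. Put
\[ N(\lambda)=(\lambda,\lambda)/2 . \]
We use the conventions of \cite[\S2]{BN} for $\U$. Thus $\Delta E_i=E_i\otimes t_i^{-1}+1\otimes E_i$ and $\Delta F_i=F_i\otimes1+t_i\otimes F_i$, and $\psi$ is the anti-involution fixing $t_i$ with $\psi(F_i)=q_i^{-1}t_iE_i$. The involution $\vee$ and the anti-involution $\#$ of $\Um$ exchange $E_i$ and $F_i$, with $a_\lambda^\vee=a_{-\lambda}$ and $a_\lambda^\#=a_\lambda$. All three maps are $\Q(q)$--linear, and
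\begin{equation}\label{eq:psi}
\psi(x)=q^{N(\lambda)-N(\mu)}x^\#\qquad(x\in a_\mu\Um a_\lambda).
\end{equation}
Let $\A\subset\Q(q)$ be the local ring at $q=0$.

Each statement below concerns one coset $\lambda+Q$. The corresponding block of $\Um$ depends only on the integers $\langle h_i,\lambda\rangle$, and so does $N$ up to an additive constant. When we compare two algebras, we adjust this constant so that the two functions $N$ agree.

\subsection{Bilinear forms}

A pairing of $\U$--modules is \emph{contravariant} if $(uv,v')=(v,\psi(u)v')$. For $\xi,\eta\in P_+$ the module $M_{\xi,\eta}=V(\xi)\otimes V(-\eta)$ is generated by $v_0=u_\xi\otimes u_{-\eta}$, and the product of the normalized contravariant forms on its factors is contravariant. The $\Um a_\lambda$ are orthogonal for the inner product of $\Um$, and on $\Um a_\lambda$ we have
\begin{equation}\label{eq:limit}
(x,y)=\lim\,(xv_0,yv_0)\qquad(\xi,\eta\to\infty,\ \xi-\eta=\lambda)
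\end{equation}
in the $q$--adic topology \cite[26.2.3]{Lu-B}. Its restriction to $\U^-\cong\U^-a_\lambda$ does not depend on $\lambda$, and satisfies $(xy,u)=(x\otimes y,r(u))$ for the twisted coproduct $r$. If $r(u)=\sum u_{(1)}\otimes u_{(2)}$ with $u_{(2)}$ of weight $-\kappa$, then
\begin{equation}\label{eq:Delta}
\Delta(u)=\sum u_{(1)}t_\kappa\otimes u_{(2)},
\end{equation}
where $t_\kappa$ acts on the weight $\mu$ by $q^{(\kappa,\mu)}$.

\subsection{Global crystal bases}\label{ss:global}

See \cite{Kas94} and \cite[Part IV]{Lu-B} for the following facts. We identify $\B$ with its crystal $\bigsqcup_\lambda\cB(\infty)\otimes T_\lambda\otimes\cB(-\infty)$. We write $\B^\pm$ for the global basis of $\U^\pm$, and also for the set of all $ba_\lambda\in\B$ with $b$ in that basis. A subspace or subquotient is \emph{based} if it is defined by subsets of the global basis. The basis $\B$ is stable under $\vee$ and $\#$, and $(x,y)\in\delta_{xy}+q\Z[[q]]$ for $x,y\in\B$.

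The map $x\mapsto xv_0$ makes $M_{\xi,\eta}$ a based quotient of $\Um a_{\xi-\eta}$, with crystal lattice $\cL(\xi)\otimes\cL(-\eta)$. Each $x\in\B$ survives for large $\xi,\eta$, and each integrable quotient of $\Um a_\lambda$ factors through some $M_{\xi,\eta}$. In a based subquotient $M$ of $M_{\xi,\eta}$ we have \cite[\S2.4]{Kas02}:
\begin{enumerate}
\item[(G1)] $F_i^nM$ is spanned by the basis elements $x$ with $\varepsilon_i(x)\ge n$.
\item[(G2)] $F_ix=[\varepsilon_i(x)+1]_i\,\tf_ix+\sum c_{x'}x'$, where $\varepsilon_i(x')>\varepsilon_i(x)+1$ and $c_{x'}\in q\,q_i^{1-\varepsilon_i(x')}\Z[q]$.
\end{enumerate}
The same holds with $E_i,\varphi_i,\te_i$.

If the diagram of $\g$ is a full subdiagram of that of $\hat\g$, then $M_{\xi,\eta}$ is a based subspace of the analogous module for $\hat\g$, with the same form. Hence each block of $\Um$ embeds in the modified algebra of $\hat\g$, preserving global bases and inner products. The values of one weight of the block on the new coroots may be prescribed arbitrarily.

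\subsection{Cells}

Write $xy=\sum_zc_{xy}^zz$ for $x,y,z\in\B$. The Laurent polynomial $c_{xy}^z$ is bar invariant, so its degree is also the order of its pole at $q=0$. We put $\deg0=-\infty$. We write $z\preceq_Lx$ if $z$ lies in every based left ideal containing $x$. This preorder is generated by the relations ``$z$ occurs in $E_ix$ or $F_ix$''. Right and two--sided ideals give $\preceq_R$ and $\preceq$. The classes of the associated equivalences $\sim_L$, $\sim_R$, $\sim$ are the left, right and two--sided cells.

\subsection{Perverse sheaves and diagram automorphisms}\label{ss:fold}

For symmetric $\g$, each $x\in\B^-$ corresponds to a simple equivariant perverse sheaf $\cP_x$ on a space of quiver representations, and multiplication corresponds to a convolution $\star$ \cite[Part II]{Lu-B}. The complex $\cP_x\star\cP_y$ is semisimple. Let $V_{xy}^{z,j}$ be the multiplicity space of $\cP_z$ in ${}^pH^j(\cP_x\star\cP_y)$. Then $c_{xy}^z=\sum_jq^j\dim V_{xy}^{z,j}$.

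A general $\g$ is obtained from a symmetric $\ul\g$ with a diagram automorphism $\sigma$, whose set of orbits is $I$. There is a bijection $b\mapsto\ul b$ from $\cB(\infty)$ onto the $\sigma$--fixed part of the crystal for $\ul\g$. It commutes with the star involution and carries $\te_i,\tf_i$ to their products over the orbit $i$ \cite[14.4.9]{Lu-B}, \cite{Kas96}. It induces bijections of the same kind for the $\cB(\pm\xi)$, for tensor products and for $\B$. The last one commutes with $\vee$ and $\#$.

The coefficients of the product and of $r$ in the basis $\B^-$ are the traces of $\sigma$ on the corresponding multiplicity spaces for $\ul\g$, where $\sigma$ acts with finite order \cite[Ch.~12--14]{Lu-B}. For integral Laurent series $f,\ul f$, write $f\ll\ul f$ if their coefficients satisfy $|f_j|\le\ul f_j$, with equality whenever $\ul f_j=1$. Thus each of these structure constants for $\g$ is $\ll$ the one for $\ul\g$.

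\subsection{Categorification}\label{ss:cat}

Let $\g$ be symmetric. Let $\mathcal U$ be the idempotent completed Kac--Moody $2$--category over $\mathbf C$, with parameters $Q_{ij}(u,v)=\pm(u-v)^{-a_{ij}}$. We write $q$ for the grading shift, and use the following results.
\begin{enumerate}
\item[(C1)] \cite{KL,W1,W2} The Hom categories of $\mathcal U$ are Krull--Schmidt, and the Grothendieck ring is the integral form of $\Um$. A $1$--morphism of class $u$ has a right adjoint, whose class is $\bar u^\#$ times a power of $q$. The $2$--morphisms between $1$--morphisms of classes $u,u'$ have graded dimension $\varpi\cdot(\bar u,u')$, where $\varpi=\prod_{n\ge1}(1-q^{2n})^{-|I|}$.
\item[(C2)] \cite{VV,Rou} Each element of $\B^-$ is the class of a projective module over the quiver Hecke algebra.
\item[(C3)] \cite[\S\S4, 5]{W1} There is a Krull--Schmidt $2$--representation $\mathcal X$ whose Grothendieck group is the integral form of $M_{\xi,\eta}$, with Hom spaces of graded dimension $(\bar v,v')$. It has objects $\cC\,\mathcal I\,\cC'$ of class $u(u_\xi\otimes u'u_{-\eta})$, where $\cC,\cC'$ have classes $u,u'$ and $\mathcal I$ is a red strand labelled $\xi$. The functor $\cC\mapsto\cC\,\mathcal I$ is full. The strands $\mathcal F_i$ and $\mathcal I$ satisfy the quiver Hecke relations in which $\mathcal I$ is a new vertex $0$, with $Q_{i0}(u,v)=(u-v)^{\langle h_i,\xi\rangle}$ and with its dot set to zero.
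\end{enumerate}

\section{Reduction to the negative part}

\subsection{Adding a vertex}

The construction in this subsection is the thickening of Fang--He \cite{FH1}, which builds on \cite{Li}. We include a proof because we need it for non-symmetric $\g$.

Fix $\xi,\eta\in P_+$ and a Weyl group element $w$, and put $V_w=\U^-u_{-w\eta}\subset V(-\eta)$. These Demazure modules are based and form a directed family with union $V(-\eta)$. The map $u\mapsto uu_{-w\eta}$ makes $V_w$ a based quotient of $\U^-$ \cite{Kas93}, \cite[\S8.2]{Kas94}.

Define $\hat\g$ by adding a vertex $0$ with $(\alpha_0,\alpha_0)=2$ and $(\alpha_0,\alpha_i)=-(\xi,\alpha_i)$. Let $\hat\U^-_1\subset\hat\U^-$ be the part of degree one in $F_0$. Then $\hat\U_1^-u_{\Lambda_0}\cong V(\xi)$, compatibly with global bases. Let $F_0$ act by zero on $V_w$, and define
\[ \pi\colon\hat\U_1^-\to M_{\xi,\eta},\qquad \pi(u)=\Delta(u)(u_{\Lambda_0}\otimes u_{-w\eta}). \]

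\begin{Lemma}\label{lem:thick}
The map $\pi$ is $\U^-$--linear with image $V(\xi)\otimes V_w$. It sends each global basis element to a global basis element or to $0$, and it is injective on those which it does not kill.
\end{Lemma}

\begin{proof}
For $u',u''\in\U^-$ we have
\begin{equation}\label{eq:pi}
\pi(u'F_0u'')=u'(u_\xi\otimes u''u_{-w\eta}).
\end{equation}
This gives the first assertion. Since $u_\xi\otimes u^+u_{-\eta}=u^+v_0$ for $u^+\in\U^+$, it also shows that $\pi$ respects the integral forms and the bar involutions.

On a given weight space and for large $\zeta$, the map $\hat\U^-\to V(\Lambda_0)\otimes\hat\U^-$, $u\mapsto\Delta(u)(u_{\Lambda_0}\otimes1)$, is identified with $V(\Lambda_0+\zeta)\to V(\Lambda_0)\otimes V(\zeta)$. So it preserves crystal lattices and induces an embedding of crystals. Composing with the based quotient map $\hat\U^-\to V_w$, we obtain the second assertion modulo $q$. A bar invariant integral element of the crystal lattice is determined by its reduction modulo $q$, so the assertion follows.
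\end{proof}

Any finite subset of $\B a_\lambda$ therefore has unique \emph{lifts} $y\mapsto\hat y$ to the global basis of $\hat\U^-$, for suitable $\xi,\eta,w$. For $x\in\B^-$ we have $c_{xy}^z=c_{x\hat y}^{\hat z}$. In symmetric type we write $V_{xy}^{z,j}$ for $V_{x\hat y}^{\hat z,j}$.

\begin{Corollary}\label{cor:dom}
We have $c_{xy}^z\ll c_{\ul x\,\ul y}^{\ul z}$ for $x\in\B^\pm$ and $y,z\in\B$. Also $(a_\lambda,z)\ll(\ul{a_\lambda},\ul z)$ for $z\in\B$.
\end{Corollary}

\begin{proof}
On crystals, $\pi$ is the embedding $\cB(\infty)\to\cB(\Lambda_0)\otimes\cB(\infty)$, followed by $b\mapsto b\otimes t_{-w\eta}\otimes u_{-\infty}$ on the second factor and by the identification of the component of $a_{-w\eta}$ with $\cB(-\eta)$. These maps are determined by Kashiwara operators, so lifting commutes with $y\mapsto\ul y$. The first assertion follows from \S\ref{ss:fold}, using $\vee$ for $\B^+$. By \eqref{eq:Delta}, $(v_0,zv_0)$ is the coefficient of $F_0\otimes s$ in $r(\hat z)$, where $s\in\B^-$ satisfies $su_{-w\eta}=u_{-\eta}$. The second assertion follows from \S\ref{ss:fold} and \eqref{eq:limit}.
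\end{proof}

\begin{Corollary}\label{cor:cat}
If $\g$ is symmetric, each $x\in\B$ is the class of an indecomposable $1$--morphism $\cC_x$ of $\mathcal U$, and every indecomposable is a shift of one of these.
\end{Corollary}

\begin{proof}
Choose a product $\mathcal S$ of divided powers of the $\mathcal E_i$ whose class sends $u_{-\eta}$ to $u_{-w\eta}$. By (C3), the rule $\mathcal F_{\mathbf i}\mathcal F_0\mathcal F_{\mathbf j}\mapsto\mathcal F_{\mathbf i}\,\mathcal I\,\mathcal F_{\mathbf j}\mathcal S$ defines a graded functor from the projective modules categorifying $\hat\U_1^-$ to $\mathcal X$. It induces $\pi$, by \eqref{eq:pi}. By (C2) for $\hat\g$ and Lemma~\ref{lem:thick}, each global basis element $v$ of $M_{\xi,\eta}$ is the class of an object. That object is indecomposable because $(v,v)\in1+q\Z[q]$. Since the $v$ form a basis, their objects are all the indecomposables of $\mathcal X$ up to shift.

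A full functor sends an indecomposable to an indecomposable or to zero. So if $u$ is the class of an indecomposable of $\mathcal U$, then $uv_0$ is zero or a power of $q$ times a global basis element, for all $\xi,\eta$. Hence $u\in q^\Z\B$.
\end{proof}

In particular, $c_{xy}^z$ and $\varpi\cdot(x,y)$ have nonnegative coefficients in symmetric type. For $c_{xy}^z$ this is the theorem of \cite{FH3}.

\subsection{Moving the middle weight}

For $x\in\B a_\nu$ we write $\nu=\nu(x)$.

\begin{Lemma}\label{lem:move}
Let $z\in a_\mu\B a_\lambda$ and $n\in N(\lambda)+\Z$. Suppose that $\deg c_{xy}^z\le n-N(\nu(x))$ for all $x\in\B^-$ and $y\in\B$. Then this holds for all $x,y\in\B$. If $g(x,y)$ is the coefficient of $q^{n-N(\nu(x))}$ in $c_{xy}^z$, then
\begin{equation}\label{eq:move}
g(x^\#,y)=g((\te_ix)^\#,\te_iy)\qquad\text{whenever }\te_ix\ne0 ,
\end{equation}
where $g(\,\cdot\,,0)=0$.
\end{Lemma}

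\begin{proof}
For $x\in a_\nu\B a_\mu$ and $y\in a_\nu\B a_\lambda$ put $\langle x,y\rangle=q^{n-N(\nu)}c_{x^\#y}^z$. By \eqref{eq:psi} this is a contravariant pairing. For large $\xi,\eta,\xi',\eta'$ it descends to $M_{\xi,\eta}\times M_{\xi',\eta'}$, because the kernels are based left ideals not containing $z^\#$ and $z$ respectively. Let $\cL,\cL'$ be the two crystal lattices.

If $v,v'$ have the same weight and are killed by $E_i$, and $F_i^{(k)}v\neq0$, then $\langle F_i^{(k)}v,F_i^{(k)}v'\rangle$ is $\langle v,v'\rangle$ times an element of $1+q\A$ depending only on $k$ and the weight. Different isotypic components for $E_i,F_i$ are orthogonal. So $\tf_i$ has an adjoint which preserves $\cL'$ and is congruent to $\te_i$ modulo $q$. In particular, $\cL_0=\{v\in\cL\mid\langle v,\cL'\rangle\subset\A\}$ is stable under $\tf_i$.

Let $\cL_w=\cL\cap(\U^+u_{w\xi}\otimes V(-\eta))$. The hypothesis says that $\cL_1\subset\cL_0$. If $s_iw>w$, then $\cL_{s_iw}$ is stable under $\tf_i$, and $\te_i^{\max}$ maps its crystal into that of $\cL_w$ \cite{Kas93}. Its weight spaces have finite rank, so Nakayama's lemma gives $\cL_{s_iw}=\sum_k\tf_i^k\cL_w$. By induction $\cL_0=\cL$, which is the first assertion. Finally, $g(x^\#,y)$ is the value of $\langle x,y\rangle$ at $q=0$, so \eqref{eq:move} follows from the description of the adjoint.
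\end{proof}

The same property of Demazure crystals shows that every $x\in\B$ is carried into $\B^+$ by a sequence of operators $\te_i$. So \eqref{eq:move} reduces the computation of $g$ to the case where its first argument lies in $\B^-$.

\section{The mass of a cell}

We define the \emph{mass} of $z\in\B$ by
\[ m(z)=\sup\{\,N(\nu(x))+\deg c_{xy}^z\mid x,y\in\B\,\}. \]
When it is finite, let $\gamma_{xy}^z$ be the coefficient of $q^{m(z)-N(\nu(x))}$ in $c_{xy}^z$.

\begin{Theorem}\label{thm:cells}
Let $\g$ be symmetrizable.

\textup{(i)} The mass is finite, $m(z^\#)=m(z)$, and $m(a_\lambda)=N(\lambda)$.

\textup{(ii)} If $z\preceq_Lx$, then $m(z)\ge m(x)$, with equality only if $z\sim_Lx$. The same holds for $\preceq_R$ and $\preceq$.

\textup{(iii)} For $z\in a_\lambda\B a_\lambda$ we have $(a_\lambda,z)\in q^{m(z)-N(\lambda)}(n_z+q\Z[[q]])$ with $n_z\in\{0,\pm1\}$. If $\g$ is symmetric, then $n_z\ge0$. The set $\cD$ of all such $z$ with $n_z\ne0$ meets the left cell of each $x\in\B$ in exactly one element $d(x)$, and $d(x)^\#=d(x)$.

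\textup{(iv)} If $\gamma_{xy}^z\ne0$, then $x\sim_Ly^\#$, $y\sim_Lz$ and $x\sim_Rz$. For $d\in\cD$,
\[ \gamma_{x^\#y}^d=\gamma_{xd}^y=n_d\,\delta_{xy}\,\delta_{d,d(x)} . \]
\end{Theorem}

The elements of $\cD$ are the \emph{distinguished involutions}. We assume that $\g$ is symmetric until \S\ref{ss:nonsym}.

\subsection{Distinguished involutions}

For $u\in a_\lambda\B a_\lambda$, let $D(u)$ be $N(\lambda)$ plus the order of vanishing of $(a_\lambda,u)$ at $q=0$.

\begin{Lemma}\label{lem:P1}
Let $x,y\in a_\mu\B a_\lambda$ and $u\in a_\lambda\B a_\lambda$. Then $N(\mu)+\deg c_{x^\#y}^u\le D(u)$. Equality requires $x=y$, and then it holds for exactly one $u=d(x)$. For this $u$ we have $u^\#=u$, and the lowest coefficients of $c_{x^\#x}^u$ and $(a_\lambda,u)$ are $1$.
\end{Lemma}

\begin{proof}
By \eqref{eq:psi},
\begin{equation}\label{eq:inner}
\varpi\cdot(x,y)=\sum_uq^{N(\lambda)-N(\mu)}\,c_{x^\#y}^u\;\varpi\cdot(a_\lambda,u).
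\end{equation}
The left side lies in $\delta_{xy}+q\Z[[q]]$, and each summand has nonnegative coefficients. This proves everything except $u^\#=u$. That follows from uniqueness, since for $x=y$ the summands of $u$ and $u^\#$ are equal.
\end{proof}

Put $m'(x)=D(d(x))$. This is finite, and $d(x)\preceq_Lx$.

\begin{Lemma}\label{lem:adj}
Let $x\in\B a_\lambda$ and $z\preceq_Lx$. Then $\deg c_{z,d(x)}^z\ge m'(x)-N(\lambda)$.
\end{Lemma}

\begin{proof}
Put $d=d(x)$ and $k=m'(x)-N(\lambda)$. Let $\cC'$ be the right adjoint of $\cC_x$. It is a shift of $\cC_{x^\#}$. Decompose $\cC'\cC_x$ into indecomposables. The resulting decomposition of $\operatorname{Hom}(\cC_x,\cC_x)\cong\operatorname{Hom}(1_\lambda,\cC'\cC_x)$ has the graded dimensions \eqref{eq:inner}. So exactly one summand receives a nonzero morphism of degree zero from $1_\lambda$, and it is $q^{-k}\cC_d$. The unit of the adjunction therefore factors through a morphism $\theta\colon1_\lambda\to q^{-k}\cC_d$.

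By the triangle identity, $\cC_x\theta\colon\cC_x\to q^{-k}\cC_x\cC_d$ is split injective. The class of $\cC$ for which $\cC\theta$ is split injective is closed under composition on the left. It is also closed under summands, because $\cC\theta$ is natural in $\cC$. Hence it contains $\cC_z$, and $\cC_z$ is a summand of $q^{-k}\cC_z\cC_d$.
\end{proof}

\begin{Proposition}\label{prop:left}
We have $x\sim_Ld(x)$ and $m(x)\ge m'(x)$. If $z\preceq_Lx$, then $m'(z)\ge m'(x)$, and equality implies $d(z)=d(x)$.
\end{Proposition}

\begin{proof}
The first assertion is Lemma~\ref{lem:adj} with $z=x$. For the second, put $d=d(x)$ and $e=d(z)$. Since $e\preceq_Lx$ and $e=e^\#$, Lemmas~\ref{lem:adj} and \ref{lem:P1} give
\[ m'(x)\le N(\lambda)+\deg c_{ed}^e\le D(e)=m'(z). \]
The second inequality is strict unless $e=d$.
\end{proof}

\subsection{A Lefschetz argument}

\begin{Lemma}\label{lem:HL}
Let $w,x\in\B^-$, $y,z\in\B$ and $k\in\Z$. Suppose that $\deg c_{x'y}^z\le k$ for all $x'\in\B^-$.

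\textup{(i)} If $c_{wz'}^z\ne0$, then $\deg c_{xy}^{z'}\le k$.

\textup{(ii)} For $k\ge0$ and each $j$ there is a canonical injection
\[ \bigoplus_{z'}V_{wz'}^{z,j}\otimes V_{xy}^{z',-k}\longrightarrow\bigoplus_{x'}V_{wx}^{x',j}\otimes V_{x'y}^{z,-k}. \]
\end{Lemma}

\begin{proof}
Replace $y,z$ by their lifts. The kernel of $\pi$ is a based $\U^-$--submodule, so every $z'$ with $c_{xy}^{z'}c_{wz'}^z\neq0$ is a lift too. We may thus work in $\hat\U^-$.

The determinant character gives an equivariant Chern class $\cP_y\to\cP_y[2]$. It induces a morphism $\ell\colon\mathcal G\star\cP_y\to\mathcal G\star\cP_y[2]$, natural in $\mathcal G$ and compatible with associativity. Up to sign, $\ell$ is a relatively ample class for the projective morphism that defines convolution. Let $V^n$ be the multiplicity space of $\cP_z$ in ${}^pH^n(\cP_w\star\cP_x\star\cP_y)$. A decomposition of $\cP_w\star\cP_x$ gives
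\begin{equation}\label{eq:V}
V^n\cong\bigoplus_{x',a}V_{wx}^{x',a}\otimes V_{x'y}^{z,n-a},
\end{equation}
with $\ell$ acting on the second factors. These lie in degrees between $-k$ and $k$, so $\ell^p=0$ on $V$ for all $p\geq0$ with $p>k$.

By the relative hard Lefschetz theorem \cite[6.2.10]{BBD}, $\ell^p$ induces an isomorphism from ${}^pH^{-p}(\cP_x\star\cP_y)$ to ${}^pH^{p}(\cP_x\star\cP_y)$. So $\ell^p$ is split injective on a summand of $\cP_x\star\cP_y$ representing ${}^pH^{-p}$. After convolution with $\cP_w$, it is injective on the corresponding summand $\bigoplus_{z',j}V_{wz'}^{z,j}\otimes V_{xy}^{z',-p}$ of $V$. This summand must vanish for $p>k$, which proves (i).

By (i), the source in (ii) is the subspace of $V^{j-k}$ that comes from $\cP_w\star{}^p\tau_{\le-k}(\cP_x\star\cP_y)$, and $\ell^k$ is injective on it. The target is the quotient of $V^{j-k}$ by the subspace that comes from ${}^p\tau_{<j}(\cP_w\star\cP_x)\star\cP_y$. That subspace is killed by $\ell^k$, since its second factors in \eqref{eq:V} have degree greater than $-k$. This proves (ii).
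\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cells} for symmetric $\g$]
Suppose that $z$ occurs in $F_iz'$ and that $m(z)$ is finite. Lemma~\ref{lem:HL}(i) gives $\deg c_{xy}^{z'}\le m(z)-N(\nu(x))$ for $x\in\B^-$, so $m(z')\le m(z)$ by Lemma~\ref{lem:move}. Applying $\vee$ gives the same for $E_i$. Lemma~\ref{lem:P1} shows that $m(u)\le D(u)$. Hence
\[ m'(x)\le m(x)\le m(d(x))\le D(d(x))=m'(x), \]
and $m=m'$. Clearly $m(z^\#)=m(z)$ and $d(a_\lambda)=a_\lambda$. This proves (i).

Proposition~\ref{prop:left} now gives (ii) for $\preceq_L$. We get it for $\preceq_R$ by applying $\#$, and for $\preceq$ because that preorder is generated by the other two. The proposition also shows that the left cells are the fibres of $x\mapsto d(x)$. For $z\in a_\lambda\B a_\lambda$ we have
\[ m(z)\le N(\lambda)+\deg c_{z,d(z)}^z\le D(z). \]
If $m(z)=D(z)$, then $z^\#=d(z)$ by Lemma~\ref{lem:P1}, and so $z=d(z)$. The converse is clear. This proves (iii).

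The formula for $\gamma_{x^\#y}^d$ is Lemma~\ref{lem:P1}. Suppose that $\gamma_{xy}^z\ne0$ with $x\in a_\mu\B a_\nu$, and put $d=d(z)$. Associativity gives
\[ \sum_uc_{xy}^uc_{z^\#u}^d=\sum_vc_{z^\#x}^vc_{vy}^d . \]
By (ii), only $u,v$ of mass at most $m(z)$ contribute. Compare the coefficients of $q^{2m(z)-N(\mu)-N(\nu)}$. On the left we get $\gamma_{xy}^z$. On the right only $v=y^\#$ can contribute, and only if $d(y)=d$. Thus $y\sim_Lz$ and $\gamma_{xy}^z=\gamma_{z^\#x}^{y^\#}$. Two more applications of this rule give $x\sim_Ly^\#$ and $z^\#\sim_Lx^\#$. The rule also shows that $\gamma_{xd}^y=\gamma_{y^\#x}^d$ for $d\in\cD$ whenever the left side is nonzero. Since $\gamma_{x,d(x)}^x\ne0$ by Lemma~\ref{lem:adj}, (iv) follows.
\end{proof}

\subsection{The non-symmetric case}\label{ss:nonsym}

\begin{proof}[Proof of Theorem~\ref{thm:cells} in general]
By Corollary~\ref{cor:dom}, Lemma~\ref{lem:move} applies to $z$ with $n=m(\ul z)$. So $m(z)\le m(\ul z)$. Applying \eqref{eq:move} to $\g$ and to $\ul\g$, we may assume that the first factor lies in $\B^-$. Corollary~\ref{cor:dom} then gives
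\begin{equation}\label{eq:gdom}
g(x,y)\ll\gamma_{\ul x\,\ul y}^{\ul z}\qquad\text{for all }x,y\in\B .
\end{equation}
By uniqueness $d(\ul x)$ is fixed by $\sigma$, so it equals $\ul d$ for some $d=d(x)\in\B$ with $d^\#=d$. By \eqref{eq:gdom}, the polynomials $c_{xd}^x$ and $c_{x^\#x}^d$ attain the degree bound, with leading coefficient $\pm1$. Hence $m(x)=m(\ul x)$, $g=\gamma$, and $x\sim_Ld(x)$. Corollary~\ref{cor:dom} also shows that $z\preceq_Lx$ implies $\ul z\preceq_L\ul x$. This gives (i) and (ii), and shows that $x\sim_Ly$ if and only if $\ul x\sim_L\ul y$.

Assertion (iii) follows from the second part of Corollary~\ref{cor:dom}, and (iv) follows up to sign from \eqref{eq:gdom}. The constant term of \eqref{eq:inner} gives $\gamma_{x^\#x}^dn_d=1$. Finally, comparing the leading coefficients of $d$ in $x^\#(xd)=(x^\#x)d$ gives $\gamma_{xd}^x\,n_d=n_d^2$.
\end{proof}

\section{Cell structure of $\Um$}

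Let $\g$ be symmetrizable. For a two--sided cell $\mathbf c$, let $\Um[\mathbf c]$ be the subquotient bimodule with basis $\mathbf c$. By Theorem~\ref{thm:cells}, the least integer $a(x)$ for which $q^{a(x)}x$ maps $\sum_{y\in\mathbf c}\A y\subset\Um[\mathbf c]$ into itself is
\[ a(x)=m(x)-N(\nu(x))\qquad(x\in\mathbf c). \]
It is finite and depends only on $\mathbf c$ and $\nu(x)$. This is the first of Lusztig's three properties \cite[\S1]{Lu-v}, \cite[\S6.2]{BN}. The other two are (i) and (iii) below, up to the signs $n_d$. Let $J$ be the free abelian group on symbols $t_x$ ($x\in\B$), with $t_xt_y=\sum_z\gamma_{xy}^zt_z$. Let $J_{\mathbf c}$ be the span of the $t_x$ with $x\in\mathbf c$.

\begin{Theorem}\label{thm:J}
\textup{(i)} The ring $J$ is associative and is the direct sum of the ideals $J_{\mathbf c}$. The elements $e_d=n_dt_d$ $(d\in\cD)$ are orthogonal idempotents, and $t_x\in e_{d(x^\#)}Je_{d(x)}$.

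\textup{(ii)} Identify $\Um[\mathbf c]$ with $\Q(q)\otimes J_{\mathbf c}$ by $x\mapsto t_x$. The left action of $\Um$ commutes with right multiplication by $J$. The resulting homomorphism $\Phi\colon\Um\to\operatorname{End}_J(\Q(q)\otimes J)$ is injective.

\textup{(iii)} For $w,y\in\B$, $x,z\in\mathbf c$ and independent variables $q,q'$,
\begin{equation}\label{eq:P3}
\sum_{u\in\mathbf c}c_{wx}^u(q)\,c_{uy}^z(q')=\sum_{u\in\mathbf c}c_{xy}^u(q')\,c_{wu}^z(q).
\end{equation}
\end{Theorem}

\subsection{Strings in a cell}

\begin{Lemma}\label{lem:string}
The left $\U$--module $\Um[\mathbf c]$ is integrable, and its weights satisfy $N(\mu)\le m(\mathbf c)$. The right action preserves $\varepsilon_i$ and $\varphi_i$, and commutes with the linear map defined on the basis by $\te_i$. The same holds with the sides exchanged by $\#$.
\end{Lemma}

\begin{proof}
For $x\in a_\mu\B$ the equation $a_\mu x=x$ gives $N(\mu)\le m(x)$. So the quotient of $\Um a_\lambda$ by the elements of mass greater than $m(\mathbf c)$ is integrable, and (G1), (G2) apply to $\Um[\mathbf c]$. By (G1), $z\preceq_Rx$ in $\mathbf c$ implies $\varepsilon_i(z)\ge\varepsilon_i(x)$. By Theorem~\ref{thm:cells}(ii) it implies $z\sim_Rx$, so equality holds. Thus the right action preserves the decomposition of $\Um[\mathbf c]$ according to $(\varepsilon_i,\varphi_i)$. By (G2), the component of $E_i$ from $(\varepsilon,\varphi)$ to $(\varepsilon-1,\varphi+1)$ is $[\varphi+1]_i\,\te_i$.
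\end{proof}

\subsection{Tails of type $A$}

\begin{Proposition}\label{prop:tails}
The identity \eqref{eq:P3} holds for symmetric $\g$.
\end{Proposition}

\begin{proof}
The identity says that two actions commute. So it suffices to treat generators $w\in\{E_i,F_i\}$ and $y\in\{E_j,F_j\}$. Fix $x,z\in\mathbf c$.

\emph{Step 1: enlarging the diagram.} Attach a chain of new vertices to $i$, so that together with $i$ it forms the diagram of $\mathfrak{sl}_n$, numbered $1,\dots,n-1$ with $i$ first. Attach a disjoint chain to $j$, forming $\mathfrak{sl}_{n'}$. Extend the weights so that the left weight of $x$ restricts to the weight $(\rho_1,\rho_2,0,\dots,0)$ of $\mathfrak{sl}_n$, where $\rho_1+\rho_2=n$. Do the same for the right weight of $x$ and $\mathfrak{sl}_{n'}$. This is possible for all large $n,n'$ of the correct parities. By \S\ref{ss:global} and the equality $m=m'$, masses do not change. Let $M$ be the bimodule of the enlarged cell. It suffices to prove \eqref{eq:P3} in $M$.

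\emph{Step 2: truncation.} By positivity, $M$ is a union of finite dimensional based left $\U(\mathfrak{sl}_n)$--modules. Let $K$ be the sum of the isotypic components whose highest weight is not a partition of $n$. The partitions of $n$ form a lower set of dominant weights, so $K$ is based \cite[27.1.8]{Lu-B}. It is a sub-bimodule. Define $K'$ in the same way on the right, and put $\bar M=M/(K+K')$.

The element $z$ survives in $\bar M$ if $n,n'$ are large. Indeed, $z_0=\te_i^{\max}z$ has the form $b_1\otimes t_\lambda\otimes b_2$ with $b_1,b_2$ supported on $I$. So $\varepsilon_l(z_0)=\max(0,-\langle h_l,\wt z_0\rangle)$ for each new vertex $l$. The weight of $z_0$ is $(\rho_1+e,\rho_2-e,0,\dots,0)$ with $e$ independent of $n$. For large $n$ this is a partition, and $z_0$ is a highest weight element for $\mathfrak{sl}_n$. Hence $z\notin K$, and similarly $z\notin K'$. The elements $u$ that contribute to \eqref{eq:P3} then survive too. So we may work in $\bar M$, whose left weights are compositions of $n$.

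\emph{Step 3: passing to the weight $(1^n)$.} Let $\rho$ be a composition with $\rho_l>0=\rho_{l+1}$. The basis elements of weight $\rho-\alpha_l$ have $\varepsilon_l\le1$. By (G2), $F_l$ acts on the weight space $\bar M_\rho$ by a matrix of integers, and $E_lF_l=[\rho_l]$ there. A sequence of such moves takes any $\rho=(\rho_1,\rho_2,0,\dots,0)$ with $\rho_1>0$ to $(1^n)$. We obtain an operator $\iota_\rho\colon\bar M_\rho\to\bar M_{(1^n)}$ with a matrix of integers. Both $\iota_\rho$ and a left inverse of it are given by elements of $\U(\mathfrak{sl}_n)$.

By quantum Schur--Weyl duality \cite{DG}, the operators on $\bar M_{(1^n)}$ given by $\U(\mathfrak{sl}_n)$ are the $\Q(q)$--polynomials in the Hecke generators $C_l=F_lE_l$. Hence $\iota\,w=h\,\iota$ for such a polynomial $h$, where we omit the subscripts of $\iota$. On the right we get $\iota'y=h'\iota'$ in the same way, with $h'$ a polynomial in operators $C'_l$.

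\emph{Step 4: the $W$--graph.} A basis element of weight $(1^n)$ has $\varepsilon_l\in\{0,1\}$. If $\varepsilon_l=1$, then $C_l$ multiplies it by $[2]$, by (G1). If $\varepsilon_l=0$, then $C_l$ sends it to an integer combination of basis elements, by (G2) and bar invariance. Thus $C_l=[2]\Pi_l+A_l$, where $\Pi_l$ is the projection onto the span of the elements with $\varepsilon_l=1$, and $A_l$ is a matrix of integers. Write $C'_k=[2]\Pi'_k+A'_k$ similarly, and restrict to the weight $(1^n),(1^{n'})$.

By Lemma~\ref{lem:string}, $\Pi_l$ commutes with $C'_k$ and $\Pi'_k$ commutes with $C_l$. Also $[\Pi_l,\Pi'_k]=0$ and $[C_l,C'_k]=0$. So $\Pi_l,A_l$ commute with $\Pi'_k,A'_k$. These four matrices do not involve $q$, so $h(q)$ commutes with $h'(q')$. The injective maps $\iota\iota'$ do not involve $q$ either, and they intertwine $w(q)$ with $h(q)$ and $y(q')$ with $h'(q')$. Hence $w(q)$ and $y(q')$ commute on $x$.
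\end{proof}

\subsection{The limit ring}

\begin{proof}[Proof of Theorem~\ref{thm:J}]
(i) Consider the coefficient of $u$ in $(xy)z=x(yz)$. Only intermediate elements of mass at most $m(u)$ contribute. By Theorem~\ref{thm:cells}(iv), the terms of degree $2m(u)-N(\nu(x))-N(\nu(y))$ are the coefficients of $t_u$ in $(t_xt_y)t_z$ and in $t_x(t_yt_z)$. The remaining assertions restate Theorem~\ref{thm:cells}(iv) and its image under $\#$.

(ii) We must show that for $x,y,z\in\mathbf c$,
\begin{equation}\label{eq:P3'}
\sum_{x'\in\mathbf c}c_{wx}^{x'}\gamma_{x'y}^z=\sum_{z'\in\mathbf c}\gamma_{xy}^{z'}c_{wz'}^z .
\end{equation}
For symmetric $\g$ this is the coefficient of $q'^{\,a(x)}$ in \eqref{eq:P3}. In general it suffices to take $w=F_i$, by $\vee$. By Lemma~\ref{lem:string} and \eqref{eq:move}, neither side changes when $(x,y)$ is replaced by $((\te_lx^\#)^\#,\te_ly)$, provided $\te_lx^\#\ne0$. So we may assume $x\in\B^-$. Apply Lemma~\ref{lem:HL}(ii) to $\ul w,\ul x,\ul y,\ul z$ with $k=a(x)$. By \eqref{eq:P3'} for $\ul\g$, the source and target have the same dimension, so the injection is bijective. Being canonical, it commutes with $\sigma$. The traces of $\sigma$ on the two spaces are the coefficients of $q^j$ in \eqref{eq:P3'}.

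For injectivity, let $u=\sum p_zz\ne0$, and choose $z$ for which $p_z$ has the least order at $q=0$. The coefficient of $z$ in $u\,d(z)$ is $\sum_{z'}p_{z'}c_{z',d(z)}^z$. By Theorem~\ref{thm:cells}(iv) the term $z'=z$ has strictly smaller order than the others. So $\Phi(u)\ne0$.

(iii) Let $L$ be the left action of $w$ with parameter $q$, and $R$ the right action of $y$ with parameter $q'$. By (ii) and its image under $\#$, the operator $L$ commutes with right multiplication by $J$, and $R$ commutes with left multiplication. For $e=e_{d(x^\#)}$ we get
\[ LR(t_x)=L(eR(t_x))=L(e)R(t_x)=R(L(e)t_x)=RL(t_x).\qedhere \]
\end{proof}

For $d\in\cD$, let $V_d$ be the left module whose basis is the left cell of $d$. We obtain the following form of the Peter--Weyl theorem.

\begin{Corollary}\label{cor:PW}
\textup{(i)} The mass defines a filtration of $\Um$ by based two--sided ideals, with associated graded $\bigoplus_{\mathbf c}\Um[\mathbf c]$. As a left module, $\Um[\mathbf c]=\bigoplus_{d\in\cD\cap\mathbf c}V_d$, and $e_dJe_{d'}$ acts by $\U$--linear maps $V_d\to V_{d'}$.

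\textup{(ii)} Each $V_d$ is integrable, and its weights satisfy $(\mu,\mu)\le2m(d)$. It has a symmetric contravariant form for which its basis is almost orthonormal.

\textup{(iii)} The module $V(\xi)\otimes V(-\eta)$ has a filtration by based submodules with associated graded $\bigoplus V_d$, the sum being over the $d\in\cD$ with $dv_0\ne0$.
\end{Corollary}

\begin{proof}
Part (i) follows from Theorems~\ref{thm:cells}(ii) and \ref{thm:J}(ii). So does (iii), since the basis of a based quotient is a union of left cells. For (ii), use Lemma~\ref{lem:string} and put $\langle x,y\rangle_d=n_d\,q^{m(d)-N(\mu)}c_{x^\#y}^d$ for $x,y\in a_\mu\B$. This form is contravariant by \eqref{eq:psi}, and symmetric because $d^\#=d$. It vanishes if $x$ or $y$ has mass greater than $m(d)$. It takes values in $\Z[q]$, with constant term $\delta_{xy}\delta_{d,d(x)}$.
\end{proof}

\section{Extremal weight modules and the cell of $a_\lambda$}

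\subsection{The module $V^{\min}(\lambda)$}

The extremal weight module $V(\lambda)$ is a based quotient of $\Um a_\lambda$ \cite[\S8]{Kas94}. Since $a_\lambda\in\cD$, we may put $V^{\min}(\lambda)=V_{a_\lambda}$ and $R_\lambda=t_{a_\lambda}Jt_{a_\lambda}$.

\begin{Theorem}\label{thm:Vmin}
Let $\lambda\in P$ be arbitrary.

\textup{(i)} The module $V(\lambda)$ has a unique contravariant form for which $(u_\lambda,\,\cdot\,)$ is the coefficient of $u_\lambda$ in the global basis. Its radical is based, and the quotient by the radical is $V^{\min}(\lambda)$. The global basis of this quotient is almost orthonormal.

\textup{(ii)} The weights of $V^{\min}(\lambda)$ satisfy $(\mu,\mu)\le(\lambda,\lambda)$. So do those of the connected component of $u_\lambda$ in the crystal of $V(\lambda)$.

\textup{(iii)} We have $\operatorname{End}_\U(V^{\min}(\lambda))^{\mathrm{op}}\cong\Q(q)\otimes R_\lambda$.
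\end{Theorem}

\begin{proof}
Let $\Um_>$ be the two--sided ideal spanned by the elements of mass greater than $N(\lambda)$. Every $x\in\B a_\lambda$ satisfies $x\preceq_La_\lambda$, so $V^{\min}(\lambda)=(\Um/\Um_>)a_\lambda$. Its weights satisfy $N(\mu)\le N(\lambda)$, and left cells are unions of connected components of the crystal by (G2). This proves (ii).

If $\langle h_i,w\lambda\rangle\ge0$, then $N(w\lambda+\alpha_i)>N(\lambda)$, and similarly for the other sign. So the generator of $V^{\min}(\lambda)$ is extremal, and $V^{\min}(\lambda)$ is a based quotient of $V(\lambda)$. The pullback of $\langle\ ,\ \rangle_{a_\lambda}$ is the form in (i). It is unique because $V(\lambda)$ is cyclic.

The ring in (iii) is $a_\lambda(\Um/\Um_>)a_\lambda$. Its structure constants are bar invariant and have degree at most $m(a_\lambda)-N(\lambda)=0$. So they are the integers $\gamma_{xy}^z$.
\end{proof}

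The bound (ii) makes explicit, for the component of $u_\lambda$, the boundedness theorem of \cite[\S9]{Kas94}. At $q=1$, integrable modules satisfying such a bound are known from lattice vertex algebras \cite{Bo}. A bilinear form on $V(\lambda)$ in general type was recently obtained from a categorification in \cite{Lee}.

\begin{Example}\label{ex:rank2}
Let $I=\{1,2\}$ and $a_{12}=a_{21}=-3$. Put $\lambda_0=\Lambda_1-\Lambda_2$ and $\lambda=2\lambda_0$. The vector $u_{\lambda_0}\otimes u_{\lambda_0}\in V(\lambda_0)^{\otimes2}$ is extremal, and its image under $F_2^{(2)}F_1$ has the nonzero component $u_{s_2s_1\lambda_0}\otimes u_{\lambda_0}$. So $\mu=\lambda-\alpha_1-2\alpha_2$ is a weight of $V(\lambda)$. Since $N(\mu)=N(\lambda)+1$, we have $V(\lambda)\ne V^{\min}(\lambda)$, and the form on $V(\lambda)$ is degenerate.
\end{Example}

\subsection{The cell of an element of $\B^-$}

Every left cell meets $\B^-$, since every connected component of the crystal does. Let $b\in\B^-$ have weight $-\beta$. For $\kappa\in Q_+$ put
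\[ p_\kappa=\max\{\deg c_{b'b''}^b\mid b',b''\in\B^-,\ \wt b''=-\kappa\},\qquad S(b)=\{\kappa\mid p_\kappa\ge0\}. \]
The finite set $S(b)$ contains $0$ and $\beta$, and $p_0=p_\beta=0$. In symmetric type its convex hull is, up to conventions, the character polytope of \cite{TW}. Let $b^\circ\in\U^-$ be the element of the dual basis corresponding to $b$. Then $b^\circ\equiv b\bmod q\cL(\infty)$, and the component of $r(b^\circ)$ with second weight $-\kappa$ is
\[ r_\kappa(b^\circ)=\sum c_{b'b''}^b\,b'^\circ\otimes b''^\circ\in q^{-p_\kappa}\cL(\infty)\otimes\cL(\infty). \]

\begin{Lemma}\label{lem:vertex}
Let $\kappa$ be a vertex of the convex hull of $S(b)$. Then $r_\kappa(b^\circ)=\pm b'^\circ\otimes b''^\circ$ for some $b',b''\in\B^-$, and $b^\circ\equiv\pm b'^\circ b''^\circ\bmod q\cL(\infty)$. In particular $p_\kappa=0$.
\end{Lemma}

\begin{proof}
Put $y=r_\kappa(b^\circ)$, and let $u\in\U^-$ be its image under multiplication. Since $r$ is multiplicative, $r_\kappa(u)$ is a sum over $\tau\in Q_+$ of terms in which the two factors of $y$ exchange pieces of weight $-\tau$. By coassociativity such a term vanishes unless $\kappa\pm\tau\in S(b)$, and this forces $\tau=0$. So $r_\kappa(u)=y$ and $(u,u)=(y,y)=(b^\circ,u)$. Hence
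\[ (b^\circ,b^\circ)=(y,y)+(b^\circ-u,b^\circ-u). \]
The left side lies in $1+q\A$. By almost orthonormality, the lowest coefficient of each term on the right is a sum of squares. So the $c_{b'b''}^b$ lie in $\A$. Being bar invariant, they are integers, and the sum of their squares is at most $1$. Since $y\neq0$, both assertions follow.
\end{proof}

\begin{Theorem}\label{thm:polytope}
\textup{(i)} For every $\lambda\in P$,
\[ \max_{\kappa\in S(b)}\bigl(N(\lambda-\kappa)+p_\kappa\bigr)\le m(ba_\lambda)\le\max_{\kappa\in S(b)}\bigl(N(\lambda-\kappa)+2p_\kappa\bigr). \]

\textup{(ii)} For all $\lambda$ outside finitely many affine hyperplanes, $ba_\lambda\sim a_{\lambda-\kappa}$, where $\kappa$ is the point of $S(b)$ at which $(\lambda,\,\cdot\,)$ is least.
\end{Theorem}

\begin{proof}
(i) The lower bound follows from the definition of $m$. Put $u=b^\circ$ and $d=d(ba_\lambda)$. The form $\langle\ ,\ \rangle_d$ takes values in $\Z[q]$ on $\B$, so $\langle ua_\lambda,ua_\lambda\rangle_d\in1+q\A$. By \eqref{eq:psi}, the coefficient of $d$ in $\psi(u)ua_\lambda$ therefore has order exactly $N(\lambda)-m(ba_\lambda)$.

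Take $\xi,\eta$ large with $\xi-\eta=\lambda$. The vector $\psi(u)uv_0$ is a sum of components of weight $(\xi-\kappa,-\eta+\kappa)$ with $0\le\kappa\le\beta$. We estimate them by pairing with $b_1u_\xi\otimes v$, where $b_1\in\B^-$ has weight $-\kappa$ and $v\in\cL(-\eta)$ has weight $-\eta+\kappa$. By \eqref{eq:Delta} and \eqref{eq:psi},
\begin{align*}
(\psi(u)uv_0,\,b_1u_\xi\otimes v)&=(uu_\xi\otimes u_{-\eta},\,u(b_1u_\xi\otimes v))\\
&=q^{N(\lambda)-N(\lambda-\kappa)}\sum_{\wt b''=-\kappa}c_{b'b''}^b\,(uu_\xi,b'^\circ b_1u_\xi)\,\bigl((b''^\circ)^\#u_{-\eta},v\bigr).
\end{align*}
Here we used $(\kappa,\xi-\kappa)+N(-\eta+\kappa)-N(-\eta)=N(\lambda)-N(\lambda-\kappa)$. The sum vanishes unless $\kappa\in S(b)$. Its first factor lies in $q^{-p_\kappa}\A$ and its last factor in $\A$. As $\xi\to\infty$, the middle factor tends to $(r_\kappa(u),b'^\circ\otimes b_1)$, so it lies in $q^{-p_\kappa}\A$ for large $\xi$.

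Let $n$ be the claimed upper bound. We have shown that $\psi(u)uv_0$ lies in $q^{N(\lambda)-n}$ times the crystal lattice. Since $dv_0\ne0$, it follows that $m(ba_\lambda)\le n$.

(ii) Fix a large constant $C$. Outside finitely many hyperplanes, the integers $(\lambda,\kappa')$ for $\kappa'\in S(b)$ differ pairwise by more than $C$. Then $\kappa$ is a vertex, so $p_\kappa=0$, and both bounds in (i) equal $N(\lambda-\kappa)$. Since $ba_\lambda\preceq a_{\lambda-\kappa}$, Theorem~\ref{thm:cells}(ii) applies.
\end{proof}

\subsection{Linkage by imaginary roots}

Let $\beta=\sum\beta_i\alpha_i\in Q_+$ be indivisible, and put
\[ H_\beta=\{\lambda\in P\mid2(\lambda,\beta)=(\beta,\beta)\}=\{\lambda\in P\mid N(\lambda-\beta)=N(\lambda)\}. \]
This affine sublattice is not empty: after ordering $I$, we may take $\langle h_i,\lambda\rangle=\beta_i+\sum_{j>i}a_{ij}\beta_j$.

\begin{Theorem}\label{thm:link}
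For all $\lambda\in H_\beta$ outside finitely many affine hyperplanes of $H_\beta$, the number of $b\in\B^-$ of weight $-\beta$ with $ba_\lambda\sim a_\lambda$ is $\dim\g_\beta$. In particular, if $\beta$ is a root, real or imaginary, then $a_\lambda\sim a_{\lambda-\beta}$.
\end{Theorem}

\begin{proof}
Put $\theta(\kappa)=(\lambda,\kappa)-(\lambda,\beta)\hgt\kappa/\hgt\beta$. The difference $N(\lambda)-N(\lambda-\kappa)-\theta(\kappa)$ does not depend on $\lambda\in H_\beta$. No $\kappa$ with $0<\kappa<\beta$ is proportional to $\beta$. So, outside finitely many hyperplanes, $|\theta(\kappa)|$ exceeds a given constant for all such $\kappa$. By Theorem~\ref{thm:polytope}(i), we then have $m(ba_\lambda)=N(\lambda)$ if and only if $\theta\ge0$ on $S(b)$. In that case $a_\lambda\sim_Lba_\lambda\sim_Ra_{\lambda-\beta}$.

It remains to count these $b$. We adapt the count of semicuspidal modules in \cite{TW}. Perturb $\theta$ to a real linear form, keeping $\theta(\beta)=0$ and the signs above, so that the slope $s=\theta/\hgt$ separates non-proportional elements of $Q_+\setminus\{0\}$. Call an element $b\in\B^-$ of weight $-\tau\neq0$ \emph{semistable} if $s\ge s(\tau)$ on $S(b)\setminus\{0\}$. Let $k_\tau$ be the number of such elements. We want $k_\beta$.

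For any $b\ne1$, let $\kappa$ be the highest among the points of least slope in $S(b)\setminus\{0\}$. It is a vertex, so Lemma~\ref{lem:vertex} gives a pair $(b',b'')$, and this pair determines $b$. By coassociativity, $S(b'')$ and $\kappa+S(b')$ lie in $S(b)$. So $b''$ is semistable, and all nonzero points of $S(b')$ have slope greater than $s(\kappa)$. By induction, $\B^-$ injects into the set of sequences of semistable elements with strictly monotone slopes. Thus, coefficient by coefficient,
\begin{equation}\label{eq:count}
\operatorname{ch}\U^-\le\prod_t\Bigl(1+\sum_{s(\tau)=t}k_\tau e^{-\tau}\Bigr).
\end{equation}

Put $\mathfrak n_t=\bigoplus_{s(\alpha)=t}\g_{-\alpha}$, the sum being over positive roots. If $b$ is semistable of weight $-\tau$, then $b^\circ$ is orthogonal to $\sum_{s(\kappa)<s(\tau)}\U^-\U^-_{-\kappa}$. The codimension of this subspace in weight $-\tau$ can only grow at $q=1$, where $\U^-$ becomes $U(\mathfrak n^-)$. Order a PBW basis of $U(\mathfrak n^-)$ with the least slopes on the right. It shows that $k_\tau\le\dim U(\mathfrak n_{s(\tau)})_{-\tau}$. Since $\operatorname{ch}\U^-=\prod_t\operatorname{ch}U(\mathfrak n_t)$, the inequality \eqref{eq:count} forces equality for every $\tau$. As $\beta$ is indivisible, $k_\beta=\dim\g_\beta$.
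\end{proof}

\begin{Example}
Let $\g$ be as in Example~\ref{ex:rank2}, and take $b=F_2F_1$. Then $S(b)=\{0,\alpha_1,\alpha_1+\alpha_2\}$, and $p_\kappa=0$ on $S(b)$. For $n\ge3$, Theorem~\ref{thm:polytope}(i) shows that the idempotents of
\[ \lambda=(n-1)\Lambda_1-n\Lambda_2\qquad\text{and}\qquad\lambda-\alpha_1-\alpha_2=n\Lambda_1-(n-1)\Lambda_2 \]
lie in one two--sided cell. The numbers $|\langle h_2,w\lambda\rangle|$ are the terms of even index in the sequence with $x_0=n$, $x_1=n-1$ and $x_{j+1}=3x_j-x_{j-1}$ for $j\in\Z$. They are all at least $n$, so the two weights are not conjugate under the Weyl group. Thus a two--sided cell can contain the idempotents of several Weyl group orbits, even when the Cartan matrix is invertible.
\end{Example}

\end{document}
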